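\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\GL}{\on{GL}}
\newcommand{\Nrd}{\on{Nrd}}
\newcommand{\Ch}{\on{Ch}}
\newcommand{\Av}{\on{Av}}
\newcommand{\SSu}{\on{SS}}
\newcommand{\tr}{\on{tr}}
\newcommand{\RG}{\on{R\Gamma}}
\newcommand{\FF}{\mathbb F}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Fb}{\bar{\mathbb F}_q}
\newcommand{\Qlb}{\bar{\mathbb Q}_\ell}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\cD}{{\cal D}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\fg}{\mathfrak g}
\newtheorem{Lm}{Lemma}
\newtheorem{Th}{Theorem}
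\newtheorem*{MTh}{Main Theorem}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\newcommand{\Step}[1]{\par\smallskip\noindent{\bf Step #1.}}
\newcommand{\sub}[2]{\par\medskip\noindent #1 \ {\it #2}\par\nopagebreak\smallskip\noindent}

\begin{document}
\title{The Rankin--Selberg kernel and quantum unique ergodicity for division algebras of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $\DD$ be a central division algebra of degree $n$ over the function field
of a curve over $\Fq$. Assume that $q$ is large in terms of $n$ and that the
characteristic exceeds $n$. We prove quantum unique ergodicity for
$\DD^\times$ in the level aspect: the mass of a newform of squarefree Iwahori
level $N$ equidistributes as $\deg N\to\infty$. The field $\Fq$ stays fixed,
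and there are no exceptional forms or levels. More generally, we bound the
scalar product of two forms weighted by a fixed test function. The main tool
is an estimate for a Rankin--Selberg kernel along Hecke correspondences,
which comes from the geometry of nilpotent Higgs fields.
\end{abstract}

\subsection{General introduction}

The Rankin--Selberg method computes the scalar product of two cusp forms on
$\GL(n)$, and Lysenko \cite{Ly} lifted its local part to sheaves. This gives
the total mass of a cusp form. To see where the mass lies, one has to insert
a test function $h$ and study
\begin{equation}
\label{triple}
\int h\,\varphi_1\overline{\varphi_2}.
\end{equation}
Quantum unique ergodicity \cite{RS} predicts that $|\varphi|^2$ tends to the
invariant measure along every sequence of eigenforms. The version for growing
level was formulated for $\GL(2)$ in \cite{KMV}.

For classical holomorphic newforms that version was proved by Nelson
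\cite{Ne} and Nelson--Pitale--Saha \cite{NPS}, following
Holowinsky--Soundararajan \cite{HS}. These proofs use the triple product
formula, which expresses (\ref{triple}) through a central $L$-value. For
$n\ge3$ and cuspidal $h$ no such formula is available, so the Riemann
hypothesis gives no direct bound. The ergodic method of Lindenstrauss
\cite{Li} does extend to higher rank: Silberman and Venkatesh \cite{SV} treat
division algebras of prime degree in the eigenvalue aspect. But it needs a
flow that preserves the limit measure, and growing squarefree level does not
provide one. For growing level in higher rank, the published results known to
us are averages over the spectrum \cite{Pe,BMMP}.

We treat individual forms, for every $n$, on the compact quotients attached to
division algebras over a function field. If $h$ is orthogonal to the
one-dimensional automorphic representations, we show that (\ref{triple}) is
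$O((\deg N)^{-1/400n^3})$. This holds for newforms of squarefree Iwahori
level $N$, and for the larger class of forms described in
Definition~\ref{Def_eigen}.

The proof has an analytic half and a geometric half. We place $h$ between two
amplifiers, raise the resulting operator to a power of order
$\deg N/\log\deg N$, and take its trace against a Rankin--Selberg operator that
isolates one automorphic representation. Cancellation comes from the many
orders in which a set of Hecke modifications can be performed. To use it we
need the Rankin--Selberg kernel to decay, on average, like a tempered spherical
function. This decay is Theorem~\ref{Th_A}, which is proved geometrically.

Several ideas are borrowed. Bounding automorphic forms through the nilpotent
cone is due to Sawin \cite{Saw}, who treated sup-norms on $\GL(2)$. The
interplay between Hecke kernels, weights and temperedness appears in
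\cite{ST}. Our operator is a simplified form of the averaging functor of
\cite{FGV}, and Sect.~3.1 is close in spirit to \cite{Ga}.
Lemma~\ref{Lm_nilp} adapts an argument of \cite{AGKRRV}. Sect.~5.1 combines the
point of view of \cite{SFFK} with the degeneration argument of \cite{WZ}.
High traces of operators built from many primes are used, for another problem,
in \cite{HR}.

\subsection{Conventions and notation}

0.2.1. Fix $n\ge2$ and put $\nu=n(n-1)/2$. Let $X$ be a smooth projective
geometrically connected curve over $\Fq$, of characteristic $p>n$, with
function field $F$ and adeles $\A_F$. Fix a central division algebra $\DD$ of
degree $n$ over $F$, ramified at the set $\Sigma$, and a maximal order $\cD$.
Fix also an idele $a$ of degree one, and a reduced divisor $M$ (possibly zero)
disjoint from $\Sigma$. The space
$$
[G]=\DD^\times\backslash(\DD\otimes\A_F)^\times/a^{\mathbb Z}
$$
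is compact, and we give it the invariant probability measure. By a
{\it character} we mean a function $\chi\circ\Nrd$ on $[G]$, where $\chi$ is an
idele class character.

The level $N$ is a nonzero reduced divisor disjoint from $\Sigma\cup M$. In
numerical expressions we write $N$ for $\deg N$, and we may assume that it is
large. Put $U=X-(\Sigma\cup M\cup N)$. Let $K_0\supset K_N$ be the principal
congruence subgroups of $\prod_x\cD_x^\times$ of levels $M$ and $M+N$.

The letter $C$ denotes constants that depend {\it only on $n$}, and may change
from line to line. Constants implied by $O$ and $\ll$ depend only on
$(X,\cD,M,a)$. We often extend scalars to $\FF_Q$, $Q=q^m$. The constant implied
by $\ll_*$ may depend on everything except $m$. The symbol $\EE$ denotes the
mean over a finite set.

Let $\Bun_N$ be the stack of locally free $\cD$-modules $\cV$ of rank one
trivialized on $M+N$. It is smooth of dimension $n^2N+O(1)$, and
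$\Bun_N(\Fq)/a^{\mathbb Z}=[G]/K_N$. Its covectors are the Higgs fields
$\phi\in H^0({\cal E}nd_\cD(\cV)^*\otimes\Omega(M+N))$. At the generic point of
$X$ these are matrices of $1$-forms, so it makes sense to call them nilpotent.
Over $U$, Morita equivalence identifies modifications of $\cV$ with
modifications of a rank $n$ bundle.

If $m$ is prime to $n$, then $\DD\otimes\FF_Q$ is a division algebra with
maximal order $\cD\otimes\FF_Q$. A $\cD$-module over $\FF_Q$ then has fewer than
$Q^n$ automorphisms, and only the identity preserves a level structure.

\medskip\noindent
0.2.2. We use mixed $\Qlb$-complexes and fix $\Qlb\simeq\mathbb C$. Weights and
perverse sheaves are as in \cite{BBD}. A {\it constituent} of a complex is a
simple subquotient of one of its perverse cohomology sheaves. A {\it class} is
a finite $\mathbb Z$-linear combination of simple perverse sheaves. We write
$[K]_m$ for the trace function of $K$ over $\FF_{q^m}$, and $\|\cdot\|$ for the
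$\ell^2$-norm, points being weighted by $1/\#\on{Aut}$. A class $K$ is
{\it null} if there is $m_0$ with $[K]_m=0$ for all $m\equiv1\bmod m_0$. In
particular $[K]_1=0$ for a null class.

Statements on $\Bun_N$ are checked on quasi-compact open substacks. These are
quotients of varieties by connected groups, so the next lemma applies to them.

\begin{Lm}
\label{Lm_orth}
i) If $K$ is null, so is its part of any given weight and support.\\
ii) If $\|[K]_m\|\ll_*q^{mw/2}$ for $m$ prime to $n$, then the part of $K$ of
weights $>w$ is null.\\
iii) If $P\ne0$ is perverse and pure of weight $w$, then
$\|[P]_m\|\ll_*q^{mw/2}$. This order of growth is attained for infinitely many
multiples $m$ of any given integer.
\end{Lm}
\begin{proof}
A simple perverse sheaf that is not geometrically simple is induced from a
constant field extension, hence is null. The others are twists of chosen
weight zero representatives $P$ of the geometric isomorphism classes. The
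functions $[P]_m$ are orthonormal up to $o(1)$ (\cite{Ka}, Sect.~1.7). So on a
suitable progression $\|[K]_m\|^2$ is asymptotic to $\sum_P|c_P(m)|^2$, where
each $c_P(m)$ has the form $\sum\pm\alpha^m$. On a progression, such a sum with
all $|\alpha|=\varrho$ either vanishes identically or has order $\varrho^m$
infinitely often. This gives i) and ii). For iii), first extend the ground field.
\end{proof}

We use the singular support $\SSu$ of \cite{Be2,Sai}, extended to $\Qlb$ in
\cite{Ba}. On a smooth variety $Y$ it has pure dimension $\dim Y$, is compatible
with smooth pull-back, and is the union of the singular supports of the
constituents. If the graph of $df$ meets $\SSu(\cG)$ at an isolated point, then
the vanishing cycles of $\cG$ are nonzero there. This follows from the Milnor
formula, the positivity of the characteristic cycle of a perverse sheaf
(\cite{Sai}, 5.9 and 5.14), and the $t$-exactness of vanishing cycles.

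\medskip\noindent
0.2.3. Let $G_N\supset J_N$ be the Weil restrictions from $N$ to $\Fq$ of $\GL(n)$
and of its upper unitriangular subgroup. Let $\mu:J_N\to\A^1$ be the trace of
the sum of the superdiagonal entries, and let $\psi$ be a nontrivial additive
character of $\Fq$. A {\it Whittaker vector} is a vector on which $J_N(\FF_Q)$
acts through $\psi\circ\tr\circ\mu$. An irreducible representation $\tau$ of
$G_N(\FF_Q)$ is {\it generic} if it contains a nonzero Whittaker vector. That
vector is then unique up to a scalar, and restriction to the mirabolic
subgroup shows that $\dim\tau\ge C^{-N}Q^{\nu N}$.

We use the following known facts.

\smallskip\noindent
(A1) In an irreducible representation of $\GL(n)$ over a local field, the
invariants of the first congruence subgroup have dimension at most the number
of complete flags over the residue field. They contain at most one generic
$\tau$, and none unless the representation is generic (cf. \cite{Vi}, III.5).

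\smallskip\noindent
(A2) Let $m$ be prime to $n$. The automorphic representations of
$(\DD\otimes\FF_Q)^\times$ transfer to the discrete spectrum of $\GL(n)$, and
satisfy multiplicity one and strong multiplicity one \cite{BR}. By (A1) and
\cite{MW}, those with a nonzero $K_N$-invariant Whittaker vector have cuspidal
transfer. By \cite{La} they correspond to irreducible local systems of rank $n$
on $U$, pure of weight zero. These are tame, since all local components have
depth zero.

\smallskip\noindent
(A3) Let $\DD\otimes\FF_Q$ be split. Consider the representations in the
spectral decomposition of $L^2$ that have a nonzero $K_N$-invariant Whittaker
vector. They are induced from unitary cuspidal representations \cite{MW}. So
they too correspond to tame Weil local systems of rank $n$ and weight zero.

\smallskip\noindent
(A4) Let $x\notin\Sigma$. On $\cD_x^\times$-invariant functions on $[G]$
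orthogonal to the characters, the mean over the minimal lower (or upper)
modifications at $x$ has norm at most $nq^{-\deg x/2}$. This follows from
\cite{BR,MW,La}, since a Speh representation that is not a character has
length at most $n/2$.

\section{The Rankin--Selberg kernel}

Let $\cH_N$ be the sum of the generic $G_N(\Fq)$-isotypic components in the space
of functions on $[G]/K_N$. We use the same notation over $\FF_Q$.

\begin{Def}
\label{Def_eigen}
A {\it generic eigenform of level $N$} is a unit vector of $\cH_N$ that lies in
an irreducible automorphic representation $\pi$ whose local system $E$ is
geometrically irreducible.
\end{Def}

Fix such a pair $\pi,E$. For an effective divisor $D$ on $U_{\FF_Q}$, let $T_D$
be $Q^{-(n-1)\deg D/2}$ times the sum over all lower modifications with
determinant divisor $D$. On a representation with local system $E$ its
eigenvalue is $\lambda(D)=\tr(\on{Fr},E^{(\deg D)}_D)$, where $E^{(d)}$ is the
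symmetric power of $E$ on $U^{(d)}$. For a closed point $x$ we have
$\|T_x\|\le n$ on $\cH_N$.

If $q^e\ge N^3$, Deligne's theorem applied to $\Qlb$ and to $E^*\otimes E$ gives
\begin{equation}
\label{pnt}
\#\{x\in U:\deg x=e\}\sim\sum_{x\in U,\ \deg x=e}|\lambda(x)|^2\sim q^e/e
\qquad(N\to\infty).
\end{equation}

Put $d=8n^2N$. On functions on $\Bun_N(\FF_Q)$ define the commuting operators
$$
\Pi=Q^{-d}\sum_{D\in U^{(d)}(\FF_Q)}\overline{\lambda(D)}\,T_D,\qquad
\Delta v(z)=Q^{-(n^2+\nu)N}\sum_{g\in G_N,\ u\in J_N}
\psi(\tr\mu(u))\,v(zgu^{-1}g^{-1}).
$$
We always compose $\Pi$ with the power of $a$ that makes it preserve degrees.
This has no effect on $[G]$. By Schur's lemma $\Delta$ kills the nongeneric
types, and acts on a generic $\tau$ by the positive scalar
$\#G_N(\FF_Q)/(Q^{n^2N}\dim\tau)$. For $y\in\Bun_N(\Fq)$, the {\it Rankin--Selberg
kernel} is the function
$$
R_y=\Pi\Delta\,\delta_y\quad\text{on }\Bun_N(\FF_Q).
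$$

\begin{Lm}
\label{Lm_RS}
Let $m$ be prime to $n$. For $\pi'$ meeting $\cH_N$, with local system $E'$, let
$\beta(\pi')$ be the eigenvalue of $\Pi$.\\
i) At most $n$ of the $E'$ are geometrically isomorphic to $E$. For these
$|\beta(\pi')|\ll C^N$, and $\beta(\pi')\ge1/2d$ if $m=1$.\\
ii) For all the others $|\beta(\pi')|\ll C^NQ^{-2n^2N}$.\\
iii) $\|R_y\|^2\ll_*Q^{-(n^2+\nu)N+O(1)}$.
\end{Lm}
\begin{proof}
i) Two such $\pi'$ differ by a twist $\zeta^{\deg\Nrd}$, and $\zeta^n=1$ because
$a$ acts trivially. The upper bound follows from $|\lambda(D)|\le n^d$. If $m=1$
then $\beta(\pi')=q^{-d}\sum_D|\lambda(D)|^2$, since $n$ divides $d$. Now use
(\ref{pnt}).

ii) The series $\sum_D\overline{\lambda(D)}\lambda'(D)t^{\deg D}$ equals
$L(U,E^*\otimes E',t)\prod_x(1+O(|t|^{2\deg x}))$. The $L$-function is a
polynomial of degree $n^2N+O(1)$ whose inverse roots have size at most $Q^{1/2}$.
So the series is $\ll C^N$ on $|t|=Q^{-3/4}$. Cauchy's inequality gives
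$|\beta(\pi')|\ll C^NQ^{-d/4}$.

iii) By ii) we may discard all $\pi'$ except those in i). By (A1), each of these
contains $Q^{O(1)}$ generic types, counted with multiplicity. So the remaining
part of $\Pi\Delta$ has squared Hilbert--Schmidt norm $\ll_*Q^{-\nu N+O(1)}$. It
commutes with $G_N(\FF_Q)$, and the orbit of $y$ has at least
$Q^{-n}\#G_N(\FF_Q)$ elements.
\end{proof}

\section{Main results}

2.1 \ We can now state the result.

\begin{MTh}
For every $n\ge2$ there is $q_0(n)$ with the following property. Assume
$q\ge q_0(n)$ and $p>n$. Let $\varphi_1,\varphi_2$ be generic eigenforms of level
$N$, and let $h$ be a function on $[G]/K_0$ orthogonal to the characters. Then
$$
\Big|\int_{[G]}h\,\varphi_1\overline{\varphi_2}\,\Big|\ll
\|h\|_\infty\,(\deg N)^{-1/400n^3}.
$$
\end{MTh}

\begin{Cor}[Quantum unique ergodicity]
\label{Cor_QUE}
Keep these assumptions on $q$ and $p$. Let $\varphi_i\in\pi_i$ be generic
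eigenforms of levels $N_i$ with $\deg N_i\to\infty$. Suppose that no $\pi_i$ is
isomorphic to its twist by a nontrivial character. Then $|\varphi_i|^2dg$
converges weakly to $dg$ on $[G]$.
\end{Cor}
\begin{proof}
A nontrivial character integrates to zero against $|\varphi_i|^2$. Let $h$ be
locally constant and orthogonal to the characters. We may replace $h$ by its
mean under $K_{N_i}$. This mean has level $M+M_i$, where $M_i\le N_i$ lies in a
finite set that depends only on $h$. Apply the Main Theorem with
$(M+M_i,N_i-M_i)$ in place of $(M,N)$.
\end{proof}

\begin{Rem}
i) Let $\varphi$ be a newform of Iwahori level $N$. This means that, for
$x\in N$, the component $\pi_x$ is an unramified twist of the Steinberg
representation and $\varphi$ is Iwahori-invariant. Then $\varphi$ generates the
Steinberg representation of $G_N(\Fq)$, which is generic. The monodromy of $E$
at $x$ is a single Jordan block, so $E$ stays irreducible on every finite cover.
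Hence all the hypotheses on $\varphi$ in the theorem and the corollary hold.
The theorem also applies to every $K_N$-invariant vector when the $\pi_x$ are
supercuspidal of depth zero and $E$ is geometrically irreducible.

\smallskip\noindent
ii) We do not treat the split group, small $q$, or levels that are not
squarefree. Nor do we treat nongeneric types, such as that of the mirabolic
newvector for $n\ge3$.
\end{Rem}

\medskip\noindent
2.2 \ Let $y,z\in\Bun_N(\Fq)$ have the same degree. Let $D=D_++D_-$ be a reduced
divisor on $U$ with $\deg D_+=\deg D_-$. Assume that $r=\deg D$ satisfies
\begin{equation}
\label{short}
(n^4+n)\,r\le N.
\end{equation}
Let $\Gamma$ be the variety of modifications of $z$ that are minimal upper at
each geometric point of $D_+$ and minimal lower at each geometric point of $D_-$.
It is a form of $(\PP^{n-1})^r$. Put $R=\dim\Gamma=(n-1)r$, and write
$i:\Gamma\to\Bun_N$, $\gamma\mapsto z_\gamma$, for the natural map. Put
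$s=4n^2/(4n^2-1)$.

\begin{Th}
\label{Th_A}
Over $\Fq$ we have
$$
\big(\EE_{\gamma\in\Gamma(\Fq)}|R_y(z_\gamma)|^s\big)^{1/s}\ll
C^Nq^{-n^2N-R/2}.
$$
\end{Th}

Here $q^{-n^2N}$ is the expected size of the kernel on the diagonal, and
$q^{-R/2}$ is the decay of a tempered spherical function. It is essential for
the application that $s>1$.

\medskip\noindent
2.3 \ Theorem~\ref{Th_A} is deduced from three statements, proved in
Sect.~3, 4 and 5. The first describes the kernel by perverse sheaves.

\begin{Th}
\label{Th_B}
On every quasi-compact open substack of $\Bun_N$, the functions $R_y$
$(m\ge1)$ are the trace functions of a class $K'+K''+K'''$ of the following kind.
The terms of $K'$ have nilpotent singular support and weight at most
$-(n^2+\nu)N+O(1)$. The terms of $K''$ have weight at most $-3n^2N+O(1)$. The
class $K'''$ is null.
\end{Th}

The second measures how far $i$ is from being transversal to the nilpotent
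cone. Let $\Ch_\gamma$ be the cone of nilpotent covectors at $z_\gamma$ that
vanish on $T_\gamma\Gamma$.

\begin{Th}
\label{Th_C}
Let $\Gamma'\subset\Gamma$ be a geometrically irreducible subvariety over $\Fq$ of
codimension $\kappa$. For generic $\gamma\in\Gamma'$,
$$
\dim\Ch_\gamma\le\nu N-R+\Big(1-\frac1{2n^2}\Big)\kappa+O(1).
$$
\end{Th}

The coefficient of $\kappa$ is less than $1$ because $\DD$ has no nonzero
nilpotent elements, and this is what allows $s>1$. The third statement turns
bounds on weights into estimates over the fixed field $\Fq$. Cover $\Gamma$ by at
most $n^r$ charts $\A^R$, which are products of Weil restrictions of standard
charts of $\PP^{n-1}$.

\begin{Th}
\label{Th_D}
On each chart, the functions $R_y\circ i$ $(m\ge1)$ are the trace functions of a
class $\sum_j\pm P_j$ of the following kind. If the simple perverse sheaf $P_j$
has weight $w_j$ and support of dimension $d_j$, then
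$$
\|[P_j]_1\|_{\ell^s}\le c_j\,q^{w_j/2+d_j(1/s-1/2)},
\qquad\text{where }\sum_jc_j\ll C^N.
$$
\end{Th}

\section{Around the Hecke property}

\sub{3.1}{Whittaker sheaves}
Call a complex on $G_N\times\Bun_N$ {\it Whittaker} if it is $J_N$-equivariant in
the second variable against $\mu^*\cL_\psi$, where $\cL_\psi$ is the Artin--Schreier
sheaf. Since $J_N$ is connected and unipotent, this property passes to
constituents.

Let $\rho$ be a direct summand of the $j$-th tensor power of the standard
representation of $\GL(n)$, with $j\ge1$. Geometric Satake gives a Hecke functor
$H_\rho$ with values in complexes on $G_N\times\Bun_N\times U$. We normalize its
kernel to be perverse of weight zero over each point of $U$. Put
$$
I_\rho\cG=\RG_c(U,\rho(E^*)\otimes H_\rho\cG).
$$
These functors preserve Whittaker complexes. For the standard representation we
write $H$ and $I$. By fusion, $H_\rho$ is a direct summand of the restriction of the
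$j$-th iterate of $H$ to the diagonal of $U^j$.

\begin{Lm}
\label{Lm_exact}
Let $P$ be a Whittaker perverse sheaf, pure of weight $w$.\\
i) $H_\rho P[1]$ is perverse and pure of weight $w+1$.\\
ii) Write $HP=(\Phi P\boxtimes E)\oplus H'P$, where no geometric summand of $H'P$
has the form $P'\boxtimes E$. Then $H'\Phi P=0$.
\end{Lm}
\begin{proof}
We may extend scalars and assume that $\DD$ is split. On a quasi-compact open
substack, a Hecke transform depends only on the restriction of its argument to
a larger quasi-compact open substack. So $L^2$-bounds for Hecke operators can be
applied to truncated trace functions. We ignore signs that come from shifts.

i) The complex $H_\rho P$ is pure of weight $w$, by properness. By (A3), the
corresponding operator at $x\in U(\FF_Q)$ has norm at most $\dim\rho$ on Whittaker
functions. Hence $\|[H_\rho P]_m\|\ll_*Q^{(w+1)/2}$. The $j$-th perverse
cohomology sheaf is pure of weight $w+j$, so it vanishes for $j>1$ by
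Lemma~\ref{Lm_orth} iii). Verdier duality gives the vanishing for $j<1$.

ii) By i), $IP$ lies in perverse degrees $\le2$, and its cohomology in degree $2$
is $\Phi P(-1)$. Its other constituents have weight $\le w+1$. Write also
$I=\sum_{x\in U(\FF_Q)}\overline{\lambda(x)}T_x$ for the operator on functions. Then
\begin{equation}
\label{top}
\|Q^{-1}I[P]_m-[\Phi P]_m\|\ll_*Q^{(w-1)/2}.
\end{equation}
For a Whittaker function $v$ put
$Bv=(T_xv-Q^{-1}\lambda(x)Iv)_{x\in U(\FF_Q)}$. Then $\|B\|\ll_*Q^{1/2}$.

We claim that $\|BI\|\ll_*Q$. By (A3) it suffices to check this on the eigenvalues
attached to a tame local system $E'$ of rank $n$ and weight zero. If $E'$ is not
geometrically isomorphic to $E$, the eigenvalue of $I$ is $\ll_*Q^{1/2}$. Otherwise
$\lambda'(x)=\zeta\lambda(x)$ with $|\zeta|=1$, and the eigenvalue of $I$ differs
from $\zeta Q$ by $\ll_*Q^{1/2}$. Each component of $B$ is then $\ll_*Q^{-1/2}$.
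The claim follows in both cases.

Together with (\ref{top}), the claim gives $\|B[\Phi P]_m\|\ll_*Q^{w/2}$. Applying
(\ref{top}) to $\Phi P$, we get $\|[H'\Phi P]_m\|\ll_*Q^{w/2}$. But $H'\Phi P[1]$ is
perverse and pure of weight $w+1$, so it vanishes.
\end{proof}

Call $P$ {\it eigen} if $H'P=0$. Lemma~\ref{Lm_exact} says that $\Phi P$ is always
eigen. So for eigen $P$ we have, geometrically,
\begin{equation}
\label{lisse}
H_\rho P\ \text{ is a direct summand of }\ \Phi^jP\boxtimes E^{\otimes j}.
\end{equation}
For a Whittaker complex $\cG$, let $w^\circ(\cG)$ be the supremum of the weights of
those constituents that are not eigen. Then
\begin{equation}
\label{raise}
w^\circ(I_\rho\cG)\le w^\circ(\cG)+j.
\end{equation}
Indeed, we may assume that $\cG=P$ is simple of weight $w$. If $P$ is eigen, then so
are all constituents of $I_\rho P$, by (\ref{lisse}). In general the constituents
have weight $\le w+2$, by Lemma~\ref{Lm_exact} i). For $j=1$ those of weight $w+2$
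come from $\Phi P(-1)$, and they are eigen.

\sub{3.2}{Singular support}
In this subsection we work over $\Fb$.

\begin{Lm}
\label{Lm_nilp}
Let $\cG$ be a complex on $\Bun_N$. Suppose that for $1\le j\le n$ the complex
$H_{\wedge^j}\cG$ is a direct summand of the external product of a complex on
$\Bun_N$ with a local system on $U$. Then $\SSu(\cG)$ consists of nilpotent Higgs fields.
\end{Lm}
\begin{proof}
Let ${\cal H}k$ be the stack of triples $(\cV\subset\cV',x)$ of type $\wedge^j$. Recall
the description of its codifferentials (cf. \cite{NY,AGKRRV}). A covector $\phi$ at
$\cV$ and a covector $(\phi',\eta)$ at $(\cV',x)$ have the same pull-back if and only
if $\phi=\phi'$ away from $x$ and $\eta$ is, up to a fixed sign, the trace of
$\phi(x)$ on the $j$-dimensional subspace that defines the modification.

Suppose that $(\cV,\phi)\in\SSu(\cG)$ is not nilpotent. Choose $x\in U$ such that
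$\phi(x)$ has an eigenvalue $\alpha\ne0$, of multiplicity $j$ say. Let $\cV'$ be the
modification along its generalized eigenspace. Then $\eta=\pm j\alpha\ne0$, as $p>n$.

Take a smooth chart $Y$ of $\Bun_N\times U$ at $(\cV',x)$. Let $\varpi:Z\to Y$ be the
base change of ${\cal H}k$, and $\cG_Z$ the pull-back of $\cG$. Let $S$ be the set of
pairs $(\zeta,\omega)$ with $\zeta\in Z$, $\omega\in T^*_{\varpi(\zeta)}Y$ and
$\varpi^*\omega\in\SSu(\cG_Z)$. We have constructed a point
$(\zeta_0,\omega_0)\in S$. A sum of generalized eigenspaces is isolated among the
invariant subspaces of its dimension. Applied to $\cV$, this shows that
$\dim S\le\dim Y$ near our point. Applied to $\cV'$, it shows that $S\to T^*Y$ is
quasi-finite there. Let $S'$ be the closure of the image of a small neighbourhood.

The tangent cone of $S'$ at $\omega_0$ has dimension at most $\dim Y$. So a generic
Lagrangian subspace meets it only at zero. As $p\ne2$, this subspace is tangent
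to the graph of $df$ for some function $f$ with differential $\omega_0$. Then
$\zeta_0$ is an isolated characteristic point of $f\circ\varpi$, and the vanishing
cycles of $\cG_Z$ at $\zeta_0$ are nonzero. By properness they form a direct summand
of the vanishing cycles of $\varpi_*\cG_Z$ for $f$. But these are zero: by hypothesis
the singular support of $\varpi_*\cG_Z$ has zero component along $U$, while $\eta\ne0$.
\end{proof}

\sub{3.3}{Proof of Theorem~\ref{Th_B}}
Let $W_0$ be the direct image with proper supports of $\mu^*\cL_\psi$ under
$$
G_N\times J_N\to G_N\times\Bun_N,\qquad(g,u)\mapsto(g,ygu).
$$
It is Whittaker, and its constituents have weight at most $2(n^2+\nu)N$. Let $W$ be
obtained from $W_0$ by the functor that lifts $Q^d\Pi$, namely integration over all
lower modifications of degree $d$ on $U$ against $(E^*)^{(d)}$.

We claim that $w^\circ(W)\le w^\circ(W_0)+d$. Stratify $U^{(d)}$ by the multiplicities
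$j_1,\dots,j_b$ of a divisor. The integral over a stratum is a direct summand of the
integral over the configuration space of $b$ ordered points. There the integrand is
obtained by iterating the functors $\on{Sym}^{j_l}E^*\otimes H_{\on{Sym}^{j_l}}$, since
the Satake sheaf of a symmetric power is constant on its support. This description
extends the integrand to $U^b$. By the open--closed triangles, each constituent
occurs in the integral over $U^b$ or over one of its closed diagonals. Such an
integral is a composite of functors $I_\rho$ whose degrees add up to $d$. So the claim
follows from (\ref{raise}).

Let $\Av$ be the functor from $G_N\times\Bun_N$ to $\Bun_N$ that lifts the operation
$v\mapsto\sum_gv(g,zg)$. It commutes with Hecke functors, and raises the weights of
constituents by at most $n^2N$. By construction
$$
R_y=Q^{-d-(n^2+\nu)N}[\Av W]_m.
$$
Restrict to a $G_N$-stable quasi-compact open substack, and expand $W$ into its
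constituents. After averaging and twisting, those that are not eigen contribute
terms of weight at most $-d+n^2N$. They form $K''$. If $P$ is eigen, all constituents
of $\Av P$ have nilpotent singular support, by (\ref{lisse}) and Lemma~\ref{Lm_nilp}.
By Lemmas~\ref{Lm_RS} iii) and \ref{Lm_orth} ii), the terms of weight greater than
$-(n^2+\nu)N+O(1)$ add up to a null class $K'''$. The remaining terms form $K'$. \qed

\section{Nilpotent Higgs fields}

\sub{4.1}{The tangent bundle along a Higgs field}
We work over $\Fb$. By Tsen's theorem there is a rank $n$ bundle $V$ such that
${\cal E}nd_\cD(\cV_z)\subset\fg:={\cal E}nd\,V$, with equality outside $\Sigma$. Up to
twist, $\cV_z$ lies in a finite set independent of $N$. So we may choose $V$ from a
finite set, and $\fg$ has a bounded number of Frobenius conjugates.

A point $\gamma\in\Gamma$ is a collection of lines or hyperplanes $\gamma_x\subset V_x$,
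$x\in D$. By the residue pairing, a Higgs field on $z_\gamma$ vanishes on
$T_\gamma\Gamma$ exactly when it is also regular on $V$ along $D$. So $\Ch_\gamma$ is
contained in the set of nilpotent $\phi\in H^0(\fg\otimes L)$ such that $\phi(x)$
preserves $\gamma_x$ for all $x\in D$. Here $L=\Omega(N+N_0)$, for a fixed divisor $N_0$
supported on $\Sigma\cup M$.

Call a nilpotent $\phi$ {\it regular} if it is regular at the generic point of $X$. It then
preserves a unique complete flag $\xi$ of subbundles. The pair $(\xi,\phi)$ is a
section of the fibration $T^*\on{Fl}(V)\otimes L\to X$. Let $\cN$ be the scheme of such
sections with $\phi$ regular. Its tangent space is $H^0(T)$, where $T$ is the
pull-back of the vertical tangent bundle:
$$
0\to\mathfrak n_\xi\otimes L\to T\to\fg/\mathfrak b_\xi\to0.
$$
We have $\deg T=\nu\deg L$. The action map $\fg\to T$ is generically surjective, so
$h^1(T)\le h^1(\fg)$. Hence
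\begin{equation}
\label{hT}
h^0(T)=\nu N+O(1).
\end{equation}
The dual of the action map is an inclusion $T^*\subset\fg$. The symplectic form gives
$T\simeq T^*\otimes L$. By the moment map property, the resulting inclusion
$T\subset\fg\otimes L$ is, up to sign, the differential of $(\xi,\phi)\mapsto\phi$.

Call $\phi$ {\it good} if it is regular and the $\Fb(X)$-span of
$H^0(T^*\otimes\Omega(D))$ consists of nilpotent matrices.

\begin{Lm}
\label{Lm_good}
The nilpotent $\phi\in H^0(\fg\otimes L)$ that are not good form a set of dimension at
most $\nu N-R+O(1)$.
\end{Lm}
\begin{proof}
If $\phi$ is not regular, use the flag of kernels of its powers in place of $\xi$.
Generically $\phi$ is a Richardson element for this flag, and the partial flag variety
has dimension at most $\nu-1$. The proof of (\ref{hT}) then bounds the dimension of
this locus by $(\nu-1)N+O(1)$.

Now fix $\theta_1,\dots,\theta_{n^2}\in H^0(\fg\otimes\Omega(D))$ whose
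$\Fb(X)$-span contains a matrix $\theta$ that is not nilpotent. Such tuples form a set of
dimension at most $n^4r+O(1)$. Let $Z\subset\cN$ be a smooth irreducible subvariety at
each point of which all the $\theta_j$ lie in $H^0(T^*\otimes\Omega(D))$. By
(\ref{short}), it suffices to show that $\dim Z\le(\nu-1)N+r+O(1)$.

Suppose not. If $\theta_j\ne0$, the subspace
$H^0(L\otimes\Omega(D)^{-1})\,\theta_j\subset H^0(T)$ has dimension at least
$N-r-O(1)$. By (\ref{hT}) it meets the tangent space of $Z$ nontrivially at every point.
Trivialize $L$ and $\Omega$ generically. Let $\mathfrak a$ be the ideal of polynomials on
matrices, with coefficients in $\Fb(X)$, that vanish at every $\phi\in Z(\Fb)$.
Differentiating along the tangent vectors just found, we see that $\mathfrak a$ is stable
under the derivative $\partial_{\theta_j}$ for each $j$. So it is stable under
$\partial_\theta$. It contains $\tr\phi^l$, and hence the constant
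$\partial_\theta^l\tr\phi^l=l!\tr\theta^l$. Since $p>n$, we get $\tr\theta^l=0$ for
$1\le l\le n$. So $\theta$ is nilpotent, a contradiction.
\end{proof}

\sub{4.2}{Proof of Theorem~\ref{Th_C}}
By Lemma~\ref{Lm_good} it suffices to consider an irreducible locally closed
$Z\subset\Gamma'\times\cN$ that dominates $\Gamma'$, and on which $\phi$ is good and
preserves every $\gamma_x$. Shrinking $Z$, we may assume that it is flat over $\Gamma'$,
with fibres of pure dimension $\nu N-R+t$, say. We may also assume that the relative
position of $\gamma_x$ and $\xi_x$ is constant on $Z$ for each $x$. We must show that
$2t\le(2-n^{-2})\kappa+O(1)$.

\Step 1
Let $\cZ\subset\Gamma\times\cN$ be the subscheme given by these relative positions and
by the conditions $\phi(x)\gamma_x\subset\gamma_x$. For fixed $\gamma_x$, the conditions
at $x$ define a smooth subvariety of $T^*\on{Fl}(V_x)$ of codimension $n-1$, stable under
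the stabilizer of $\gamma_x$. Indeed, for a line the requirement
$\gamma_x\subset\xi_j$, $\gamma_x\not\subset\xi_{j-1}$ has codimension $n-j$, and
$\phi(x)\gamma_x=0$ imposes $j-1$ further linear conditions. The case of a hyperplane is dual.

Let $T_\gamma\subset T$ be the subsheaf of sections tangent to these subvarieties. It has
colength $R$ and contains $T(-D)$. The tangent space of $\cZ$ fits into an exact sequence
\begin{equation}
\label{tangent}
0\to H^0(T_\gamma)\to T\cZ\to T_\gamma\Gamma\to H^1(T_\gamma).
\end{equation}
Here $T_\gamma\Gamma=\oplus_x\fg_x/\mathfrak p_x$, where $\mathfrak p_x$ is the stabilizer of
$\gamma_x$. The last arrow is the action map to $T/T_\gamma$ followed by the coboundary.
So its transpose is the residue map
$$
\on{res}:\ \Theta:=H^0(T_\gamma^*\otimes\Omega)\to\oplus_x\mathfrak p_x^\perp .
$$
We have $\Theta\subset H^0(T^*\otimes\Omega(D))$, so the $\Fb(X)$-span of $\Theta$ consists of
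nilpotent matrices. We may assume that $t_1=\dim\Theta$ is constant on $Z$. By Riemann--Roch,
$h^0(T_\gamma)=\nu N-R+t_1+O(1)$.

\Step 2
We show that $t_1\le\kappa+O(1)$. The elements of $\Theta$ are nilpotent covectors to the
stack of parabolic bundles $(V,\gamma)$. Choose a smooth chart $Y$ of the stack of rank $n$
bundles through $V$, and let $\Gamma_Y$ be the corresponding chart of the stack of parabolic
bundles.

The nilpotent covectors form an isotropic subset of $T^*\Gamma_Y$. The usual argument
(cf. \cite{Lau}) works in any characteristic. On a dense open subset of each component, the
kernel flag of the covector $\theta$ is a family of flags of subbundles, in constant position
relative to the $\gamma_x$. A tangent vector then deforms $(V,\gamma)$ by a cocycle that
preserves this flag, and such a cocycle pairs to zero with $\theta$. So the Liouville form
vanishes.

This subset therefore has dimension at most $R+\dim Y$. Its part over $\{V\}\times\Gamma'$ has
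dimension at least $R-\kappa+t_1$, which gives the claim.

\Step 3
By Lang--Weil there is a point $(\gamma,\xi,\phi)\in Z$ with $\gamma\in\Gamma'(\FF_Q)$ and $m$
prime to $n$. Let $\sigma$ be the Frobenius of $\Fb/\FF_Q$. It acts semilinearly on
$\DD\otimes\Fb$, the generic fibre of $\fg$. Let $\mathfrak s$ be the $\Fb(X)$-span of $\Theta$.

The spaces $\mathfrak s\cap\sigma\mathfrak s\cap\dots\cap\sigma^j\mathfrak s$ decrease strictly until
they become $\sigma$-stable, which happens for some $j\le n^2$. A $\sigma$-stable subspace
descends to $\DD\otimes\FF_Q$, and this algebra has no nonzero nilpotent elements. Hence
$\bigcap_{j=0}^{n^2}\sigma^j\Theta=0$. The codimension of this intersection in $\Theta$ is at
most $n^2$ times that of $\Theta\cap\sigma\Theta$. It follows that
$\dim(\Theta+\sigma\Theta)\ge(1+n^{-2})t_1$. The kernel of $\on{res}$ on this sum lies in
$H^0((\fg+\sigma\fg)\otimes\Omega)$, so
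$$
\dim\on{res}(\Theta+\sigma\Theta)\ge(1+n^{-2})\,t_1-O(1).
$$

\Step 4
Since $\Gamma'$ is defined over $\Fq$, the conjugate variety $\sigma Z$ is also flat over
$\Gamma'$. So $Z\times_{\Gamma'}\sigma Z$ has pure dimension $R-\kappa+2(\nu N-R+t)$. It lies in
$\cZ\times_\Gamma\sigma\cZ$, and it contains the pair formed by our point and its conjugate.
By (\ref{tangent}), the tangent space of $\cZ\times_\Gamma\sigma\cZ$ at this pair has dimension
$$
2h^0(T_\gamma)+R-\dim\on{res}(\Theta+\sigma\Theta)\le2(\nu N-R)+R+(1-n^{-2})\,t_1+O(1).
$$
Hence $2t\le\kappa+(1-n^{-2})t_1+O(1)$, and Step 2 completes the proof. \qed

\section{Betti numbers}

\sub{5.1}{Polar degrees}
Let $\cF$ be a complex on a projective space over an algebraically closed field. Let
$\Lambda_j$ be a generic linear subspace of codimension $j$. Denote by $b_j$ and $\chi_j$ the
total Betti number and the Euler characteristic of $\RG(\Lambda_j,\cF)$. Take two further
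generic hyperplanes $H_1,H_2$. Let $\delta_j$ be the total dimension of the cohomology of $\cF$
on $\Lambda_j-H_1$ relative to its intersection with $H_2$. Put
$$
c(\cF)=\sum_j\delta_j.
$$
Up to a shift, this relative cohomology is a $t$-exact functor (\cite{Be1}, Lemma 3.3). So
$c(\cF)$ is the sum of $c(P)$ over the constituents $P$ of $\cF$, counted with multiplicity.
For a perverse sheaf, $\delta_j=|\chi_j-2\chi_{j+1}+\chi_{j+2}|$.

\begin{Lm}
\label{Lm_polar}
i) $c(\cF)\le4\sum_jb_j$ and $b_0\le3^{\dim\on{supp}\cF}c(\cF)$.\\
ii) Restriction to an arbitrary linear subspace does not increase $c$.\\
iii) Let $P$ be a perverse sheaf on $\PP^R$ over $\Fq$, of weights $\le w$ and with support of
dimension $\le e$. Then on $\A^R(\Fq)$ we have
$\|[P]_1\|_{\ell^s}\le c(P)\,q^{w/2+e(1/s-1/2)}$.
\end{Lm}
\begin{proof}
i) The exact sequence of a pair and the Gysin sequence of a generic hyperplane give
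$|b_j-\delta_j|\le2b_{j+1}+b_{j+2}$. Both inequalities follow.

ii) It suffices to treat a simple perverse sheaf $P$ and a hyperplane $H_0$ that does not
contain its support. Then $P|_{H_0}[-1]$ is perverse. Join $H_0$ to a generic hyperplane by a
pencil, and pull $P$ back to the total space, where it is again perverse. Let $\Psi$ be the
perverse sheaf of nearby cycles at $H_0$. Since vanishing cycles are perverse,
$P|_{H_0}[-1]$ is a subobject of $\Psi$. Nearby cycles commute with restriction to a generic
$\Lambda_j$, by smooth base change along the universal linear subspace. By properness we get
$\chi_j(\Psi)=-\chi_{j+1}(P)$. So $\delta_j(P|_{H_0})\le\delta_j(\Psi)=\delta_{j+1}(P)$.

iii) Use induction on $R$; the case $R=0$ is clear. We may assume that $P$ is simple. If it is
supported in one of the $q$ hyperplanes $x_1=\alpha$, we are reduced to $R-1$. Otherwise its
restriction to each of them, shifted by $[-1]$, is perverse of weights $\le w-1$ with support
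of dimension $\le e-1$. By ii) the norm is then at most
$q^{1/s}c(P)q^{(w-1)/2+(e-1)(1/s-1/2)}$, which is the stated bound.
\end{proof}

\sub{5.2}{Symmetric powers of a tame local system}
Let $\cL$ be a line bundle of degree $d$ on $X$, defined over $\Fq$. Consider
$\A^l=H^0(\cL)\times\A^{l'}$, where $l\le CN+O(1)$, and write $f$ for the first coordinate.
Let $\cG$ be the pull-back of $(E^*)^{(d)}$ under $f\mapsto\on{div}f$, extended by zero from the
affine open set where $f$ has no zeros outside $U$.

\begin{Lm}
\label{Lm_betti}
If $Z\subset\A^l$ is defined by equations of degree at most $n$, then the total Betti number of
$\RG_c(Z,\cG)$ is $\ll C^N$.
\end{Lm}
\begin{proof}
\Step 1
The map $U^d\to U^{(d)}$ is a finite flat local complete intersection morphism. So, on the above
open set, $\cG$ is a direct summand of the finite direct image of a local system on a local
complete intersection. Hence $\cG[l]$ is perverse, and so is its extension by zero to $\PP^l$.
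Apply Lemma~\ref{Lm_polar} i) and ii) in the Veronese embedding of degree $n$. They reduce the
assertion to the bound $|\chi_c(Z,\cG)|\ll C^N$ for all $Z$ as in the statement.

\Step 2
We show that this Euler characteristic does not change if $E^*$ is replaced by $\Qlb^{\,n}$. By
Deligne's theorem \cite{Il}, the Euler characteristic of a local system depends only on the
Brauer traces of its reduction mod $\ell$ at elements of $p$-power order (including $1$) in the
inertia groups at infinity.

Let $X'\to X$ be the tame Galois cover, with group $\Lambda$, that trivializes a reduction of
$E^*$. Stratify $Z$ into smooth pieces on which the multiplicities $j_1,\dots,j_b$ of $\on{div}f$
are constant. On such a piece, a reduction of $\cG$ is given by a tensor product of symmetric
powers, viewed as a representation of $\Lambda^b\rtimes S$ for a subgroup $S\subset S_b$.
Compactify the corresponding cover so that it maps equivariantly to $(X')^b$. An element of
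$p$-power order with a fixed point on $(X')^b$ has trivial cycle products in $\Lambda$, by tameness.
So it is conjugate to an element of $S$, and its Brauer trace depends only on the rank of $E$.

\Step 3
The sheaf $(\Qlb^{\,n})^{(d)}$ is the sum, over $d_1+\dots+d_n=d$, of the direct images of the
constant sheaf from $\prod U^{(d_j)}$. It remains to bound the Betti numbers of the variety that
parametrizes a point of $Z$ and a decomposition $\on{div}f=\sum D_j$ with $D_j\in U^{(d_j)}$.

Fix a geometric point $\infty$ over $\Sigma$, and a finite map $t:X\to\PP^1$ whose only pole is
$\infty$. A divisor $D_j$ is the same as a point $\cM_j\in\on{Pic}^0X$, rigidified at $\infty$,
together with a section $f_j$ of $\cM_j(d_j\infty)$ with leading coefficient $1$. The class of
$\cL(-d\infty)$ lies in a finite set. The tuples $(\cM_j)$ with
$\otimes\cM_j\simeq\cL(-d\infty)$ form finitely many affine strata, independent of $d$. Over each
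of them we can choose such an isomorphism, and split every $t_*\cM_j$ into line bundles.

Then $f_j$ becomes a vector of polynomials in $t$ with $d_j+O(1)$ coefficients in all. The
structure constants of multiplication, and of the $O(1)$ conditions at $\infty$, form a fixed
finite list of functions on the stratum. Adjoin them as coordinates, together with $O(1)$ more so
that the stratum is cut out by quadrics. The remaining conditions are $f=\alpha f_1\cdots f_n$, and
$\alpha_xf(x)=1$ for $x\notin U$, in new variables $\alpha,\alpha_x$.

We obtain $O(1)$ closed subvarieties of affine spaces of dimension $l''\le CN+O(1)$, defined in
degree at most $n+2$. By (\cite{WZ}, Sect.~1.1), a closed subvariety of $\A^{l''}$ defined in degree
at most $\delta$ has total compactly supported Betti number less than $3(24\delta+12)^{l''}$.
\end{proof}

\sub{5.3}{Proof of Theorem~\ref{Th_D}}
Let $\cV'$ be the twist of $\cV_y$ by the power of $a$ that lowers its degree by $d$. Up to a factor
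$Q^{-j}$, with $j$ independent of $m$ and $\gamma$, the value $R_y(z_\gamma)$ equals
$$
\sum_{\iota,g,u}\overline{\lambda(\on{div}\Nrd\iota)}\;\psi(\tr\mu(u)).
$$
Here $g\in G_N$ and $u\in J_N$. The map $\iota:\cV'\to\cV_{z_\gamma}$ is $\cD$-linear and invertible
outside $U$, and it equals $1$ on $M$ and $gug^{-1}$ on $N$.

Conjugation by diagonal matrices shows that, for fixed $\iota$, the number of pairs $(g,u)$ with
$\mu(u)=\alpha$ is the same for all $\alpha\ne0$. So the additive character may be replaced by the
difference of the characteristic functions of $\mu=0$ and $\mu=1$.

The map $\iota$ lies in the vector space $\on{Hom}_\cD(\cV',\cV_z(D))$, of dimension at most
$CN+O(1)$. On a chart of $\Gamma$, the condition that it land in $\cV_{z_\gamma}$ has degree at most
two in $(\iota,\gamma)$. The reduced norm $f=\Nrd\iota$ has degree $n$ in $\iota$. It is a section of
a line bundle $\cL$ of degree $d$ that does not depend on $\gamma$.

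So the conditions $\mu=0$ and $\mu=1$ give two subvarieties $Z_0,Z_1$ as in Lemma~\ref{Lm_betti}, in
the coordinates $(f,\gamma,\iota,g,g^{-1},u)$. Let $\cF_0,\cF_1$ be the direct images with proper
supports of $\cG|_{Z_0},\cG|_{Z_1}$ on $\A^R\subset\PP^R$. Then $R_y\circ i$ is the trace function of
a Tate twist of $\cF_0-\cF_1$. By Lemmas~\ref{Lm_betti} and \ref{Lm_polar} i), we have
$c(\cF_0)+c(\cF_1)\ll C^N$. Now apply Lemma~\ref{Lm_polar} iii) to the constituents. \qed

\section{Proof of Theorem~\ref{Th_A} and of the Main Theorem}

\sub{6.1}{Proof of Theorem~\ref{Th_A}}
We need a bound for the amplitude of an inverse image.

\begin{Lm}
\label{Lm_ampl}
Let $f:S\to Y$ be a morphism of smooth varieties, and $P$ a perverse sheaf on $Y$. Suppose that the
covectors of $\SSu(P)$ at $f(\zeta)$ that vanish on $T_\zeta S$ form a cone of dimension at most $c$.
Then near $\zeta$ the complex $f^*P$ lies in perverse degrees at most $c+\dim S-\dim Y$.
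\end{Lm}
\begin{proof}
Suppose first that $f$ is $\SSu(P)$-transversal. Factoring $f$ through its graph, we reduce to the
inclusion of a fibre of a smooth map $Y\to\A^j$. Near this fibre the map is $\SSu(P)$-transversal,
hence locally acyclic. So $f^*P$ is an iterated nearby cycle complex, and $f^*P[\dim S-\dim Y]$ is
perverse.

In general choose $c$ tangent vectors at $f(\zeta)$ whose annihilator meets the cone only at zero.
\'Etale locally, extend $f$ to $S\times\A^c$ with these derivatives. The extension is transversal near
$(\zeta,0)$, and restriction to $S\times0$ is right $t$-exact.
\end{proof}

Using a smooth chart, we may apply the lemma to $i:\Gamma\to\Bun_N$. Call a simple perverse sheaf on
$\Gamma$, with support of codimension $\kappa$, {\it admissible} if its weight is at most
$$
-2n^2N+(1-1/2n^2)\,\kappa+O(1).
$$

Let $P$ be a term of the class $K'$ of Theorem~\ref{Th_B}. Let $P'$ be a geometrically simple
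constituent of $i^*P$, with support $\Gamma'$. Apply Lemma~\ref{Lm_ampl} at a generic point $\gamma$ of
$\Gamma'$. It shows that the weight of $P'$ is at most
$$
-(n^2+\nu)N+\dim\Ch_\gamma+R-n^2N+O(1).
$$
By Theorem~\ref{Th_C}, $P'$ is admissible. The constituents of $i^*K''$ are admissible too, since
$i^*$ raises their weights by at most $R\le N$. Constituents that are not geometrically simple are null.
So $i^*(K'+K''+K''')$ is a combination of admissible sheaves plus a null class.

On a chart this class has the same trace functions as the class of Theorem~\ref{Th_D}. By
Lemma~\ref{Lm_orth} i), the inadmissible terms of the latter add up to a null class. So they
contribute nothing over $\Fq$. Since $1/s-1/2=\frac12(1-1/2n^2)$, an admissible $P_j$ satisfies
$$
w_j/2+d_j(1/s-1/2)\le-n^2N+R(1/s-1/2)+O(1).
$$
Sum over $j$ and over the charts, and use $\#\Gamma(\Fq)\ge q^R$. \qed

\sub{6.2}{Two modifications}
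From now on we work over $\Fq$. We may assume that the function $h$ of the Main Theorem is real and that
$|h|\le1$. Choose $e$ with $N^3\le q^e<qN^3$, and {\it from now on write $Q=q^e$}. Let $\cP$ be the set of
closed points of $U$ of degree $e$. For $x\in\cP$ write
$$
T_xv(z)=Q^{-(n-1)/2}\sum_\gamma v(z\gamma),\qquad T_x^*v(z)=Q^{-(n-1)/2}\sum_\alpha v(z\alpha).
$$
Here $\gamma$ and $\alpha$ run over coset representatives in $\GL_n(F_x)$, and each set is indexed by
$\PP^{n-1}(\FF_Q)$. Representatives at different points commute.

\begin{Lm}
\label{Lm_box}
Let $\alpha$ and $\gamma$ run over the representatives at two different points $x',x\in\cP$. For every
$z\in[G]$, the operator $v\mapsto\EE_\gamma h(z\alpha\gamma)v(\gamma)$ has norm $\ll Q^{-1/4}$ with
respect to the uniform probability measures.
\end{Lm}
\begin{proof}
Put $h_{\alpha,\alpha'}(z)=h(z\alpha)h(z\alpha')$. The fourth power of the norm is at most
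$\EE_{\alpha,\alpha'}|\EE_\gamma h_{\alpha,\alpha'}(z\gamma)|^2$. This is a function on the fixed finite
set $[G]/K_0$, so it suffices to bound its integral. The terms with $\alpha=\alpha'$ contribute
$O(Q^{-1})$. By (A4), so does the component of $h_{\alpha,\alpha'}$ orthogonal to the characters.

The determinant maps the stabilizer of a pair of cosets $\alpha,\alpha'$ onto the units at $x'$. So only
the $O(1)$ characters $\chi$ that are $K_0$-invariant can occur in $h_{\alpha,\alpha'}$. By double
transitivity, $\langle h_{\alpha,\alpha'},\chi\rangle$ takes the same value for all $\alpha\ne\alpha'$.
Its mean over all pairs is $O(Q^{-1})$, by (A4) applied to $h$ and $h\chi$. So this common value is
$O(Q^{-1})$.
\end{proof}

\sub{6.3}{Averaging over orders}
Put $\delta=1/2(n^4+n)$, and let $k$ be the largest even integer with $ek\le\delta N$. Consider a word
\begin{equation}
\label{word}
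(T_{x_1'}^*hT_{x_1})\cdots(T_{x_k'}^*hT_{x_k}),\qquad x_j,x_j'\in\cP.
\end{equation}
Call a bracket {\it free} if each of its two points occurs only once in the word. Let $k'$ be the number
of free brackets.

The value at $y$ of (\ref{word}) applied to a function is a sum over paths of $2k$ modifications. Fix the
modifications in the brackets that are not free, and let $z$ be the result of applying them to $y$. The
other modifications then form a point $\gamma\in\Gamma(\Fq)$ as in Sect.~2.2. Here $r=2ek'$, so
(\ref{short}) holds, and the path ends at $z_\gamma$.

Permuting the points $x_j$ among the free brackets changes neither $\Gamma$ nor $z_\gamma$. Let
$h_*(\gamma)$ be the mean, over these permutations, of the product of the $k$ values of $h$ along the path.

\begin{Lm}
\label{Lm_orders}
For large $N$ we have $\EE_\gamma|h_*(\gamma)|^2\le2^k/k'!$.
\end{Lm}
\begin{proof}
Write $\alpha_1,\dots,\alpha_{k'}$ for the modifications at the points $x_j'$ of the free brackets, in their
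order. Write $\gamma_x$ for the modification at a permuted point $x$. In this proof norms are mean squares
in all these variables.

Let $S$ be a set of $j$ permuted points. Place them in the first $j$ free brackets, and take the product of
the values of $h$ in all brackets that precede the next free one (in all brackets if $j=k'$). Let $h_S$ be
the mean of this product over the orders of $S$. It depends only on $\alpha_1,\dots,\alpha_j$ and on the
$\gamma_x$ with $x\in S$. We have $|h_\emptyset|\le1$, and $h_S=h_*$ for $j=k'$.

The values of $h$ that come after the $j$-th free bracket do not depend on the order of $S$. Hence
$$
|h_S|\le|\EE_{x\in S}\,v_{S-x}|,\qquad\text{where}\quad
v_{S'}=h_{S'}\cdot h\Big(yg\,\alpha_1\cdots\alpha_j\prod_{x\in S'}\gamma_x\Big).
$$
Here $g$ is the product of the fixed modifications that precede the $j$-th free bracket.

Let $x\ne\tilde x$ lie in $S$. Since $v_{S-x}$ does not depend on $\gamma_x$, and similarly for $\tilde x$,
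$$
\langle v_{S-x},v_{S-\tilde x}\rangle=
\langle\EE_{\gamma_{\tilde x}}v_{S-x},\ \EE_{\gamma_x}v_{S-\tilde x}\rangle.
$$
The function $h_{S-x}$ does not depend on $\alpha_j$. So Lemma~\ref{Lm_box}, applied in the variables
$(\alpha_j,\gamma_{\tilde x})$, gives $\|\EE_{\gamma_{\tilde x}}v_{S-x}\|\ll Q^{-1/4}\|h_{S-x}\|$. Therefore
$$
\|h_S\|^2\le\big(1/j+O(Q^{-1/2})\big)\max_{x\in S}\|h_{S-x}\|^2.
$$
As $Q\ge N^3$ and $j\le N$, the factor is at most $2/j$. Now use induction on $j$.
\end{proof}

\sub{6.4}{End of the proof}
Let $\lambda_1,\lambda_2$ be the Hecke eigenvalues of $\varphi_1,\varphi_2$. Choose $\zeta$ with $|\zeta|=1$ and
$\zeta\,\EE_{x\in\cP}\overline{\lambda_1(x)}\lambda_2(x)\ge0$. Define operators on $\cH_N$ by
$$
T=\EE_{x\in\cP}\,\overline{(\lambda_1(x)+\zeta\lambda_2(x))}\;T_x,\qquad A=T^*hT.
$$
By (\ref{pnt}), the eigenvalues of $T$ on $\varphi_1$ and $\varphi_2$ have size at least $1/2$. The operator $A$ is
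self-adjoint, has norm at most $C$, and commutes with $G_N(\Fq)$. Since $k$ is even,
\begin{equation}
\label{jensen}
|\langle h\varphi_1,\varphi_2\rangle|\le4\|A\varphi_1\|\le4\langle A^k\varphi_1,\varphi_1\rangle^{1/k}.
\end{equation}

Form $\Pi$ and $R_y$ from the representation $\pi$ that contains $\varphi_1$. Let $p_{\pi'}$ be the orthogonal
projection to $\pi'\cap\cH_N$. Then
$$
\tr(A^k\Pi\Delta)=\sum_{\pi'}\beta(\pi')\tr(A^k\Delta\,p_{\pi'}),
$$
and all the traces on the right are nonnegative. The operator $p_\pi A^kp_\pi$ has the form
$\oplus_\tau\on{id}_\tau\otimes A_\tau$ with $A_\tau\ge0$. So
$$
\tr(A^k\Delta\,p_\pi)\ge C^{-N}\sum_\tau\tr A_\tau\ge C^{-N}\langle A^k\varphi_1,\varphi_1\rangle.
$$
We have $\dim\cH_N\ll q^{n^2N}$. So Lemma~\ref{Lm_RS} shows that the trace norm of $\Pi\Delta$ is $\ll C^N$, and that
\begin{equation}
\label{lower}
\langle A^k\varphi_1,\varphi_1\rangle\ll C^N\big(|\tr(A^k\Pi\Delta)|+q^{-n^2N}\big).
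\end{equation}

Expand $A^k$ as a mean of words (\ref{word}). The coefficients have size at most $C^k$, and are invariant under
permutations of the $x_j$. Put $\varepsilon=1/100n^3$.

First consider the words with $k-k'>\varepsilon k$. In such a word, at least $\varepsilon k/2$ of the $2k$ points
repeat an earlier one. By (\ref{pnt}), the proportion of these words is at most
$4^k(2k/\#\cP)^{\varepsilon k/2}\le4^kN^{-\varepsilon k/2}$. Each word has norm at most $n^{2k}$ on $\cH_N$. So
these words contribute $\ll C^NN^{-\varepsilon k/2}$ to $\tr(A^k\Pi\Delta)$.

For each of the other words, average over the permutations of Sect.~6.3. The trace against $\Pi\Delta$ becomes
$$
Q^{-(n-1)k}\sum_{y\in[G]/K_N}\ \sum_{\text{fixed modifications}}\ \sum_{\gamma\in\Gamma(\Fq)}
h_*(\gamma)R_y(z_\gamma).
$$
There are $\ll q^{n^2N}$ points $y$, and at most $4^kQ^{2(n-1)k}$ paths from each. We have
$q^{R/2}=Q^{(n-1)k'}$. The exponent conjugate to $s$ is $4n^2$, and $|h_*|\le1$. So H\"older's inequality,
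Theorem~\ref{Th_A} and Lemma~\ref{Lm_orders} bound this expression by
$$
\ll C^NQ^{(n-1)(k-k')}(k'!)^{-1/4n^2}.
$$
For large $N$ we have $Q\le N^4$ and $k'!\ge(k/2)!\ge N^{k/3}$. The bound is then at most
$C^NN^{k/25n^2-k/12n^2}\le C^NN^{-\varepsilon k/2}$. Also $N^k\le q^N$. So (\ref{lower}) gives
$$
\langle A^k\varphi_1,\varphi_1\rangle\ll C^NN^{-\varepsilon k/2}.
$$

Finally, $N^k\ge q^{ek/4}\ge q^{\delta N/5}$ for large $N$. Choose $q_0(n)$ so that
$q_0(n)^{\varepsilon\delta/20}\ge C$. For $q\ge q_0(n)$ we get $C^N\le N^{\varepsilon k/4}$, and (\ref{jensen}) yields
$|\langle h\varphi_1,\varphi_2\rangle|\ll N^{-\varepsilon/4}$. This proves the Main Theorem. \qed

\end{document}
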